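\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
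\allowdisplaybreaks

\title{Optimal Sparsifiers for All Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every weighted Cayley graph over every finite group $G$ has an $\eps$-spectral sparsifier that is a Cayley graph with $O(\eps^{-2}\log|G|)$ generators, and that one can be found in deterministic polynomial time. Basu, Kothari, Meka and Tudose \cite{BKMT26} obtained this size for abelian groups with a randomized algorithm. For general groups the previous bound was $O(\eps^{-2}\log^4|G|)$. More generally, if a graph is invariant under a group with vertex orbits $V_1,\dots,V_k$, then it has an invariant sparsifier with $O(\eps^{-2}\sum_i\log(2|V_i|))$ edge orbits. For the trivial group this is the bound of Batson, Spielman and Srivastava \cite{BSS14}.

The proof uses no volume estimates. We sample edge orbits and repair the sample by a semidefinite program. Schoenberg's theorem turns dual solutions of this program into bounded positive definite kernels, for which an additive concentration bound is enough.
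\end{abstract}

\section{Introduction}

A sparsifier of a graph is a reweighted subgraph with few edges that can stand in for the original. Bencz\'ur and Karger \cite{BK96} constructed sparsifiers that preserve all cuts, and Spielman and Teng \cite{ST11} introduced sparsifiers that preserve the whole Laplacian quadratic form. After the work of Spielman and Srivastava \cite{SS11}, Batson, Spielman and Srivastava \cite{BSS14} showed that $O(n/\eps^2)$ edges suffice for every graph on $n$ vertices.

These constructions ignore any symmetry that the graph has. A Cayley graph is described by its generators, and a sparsifier that is again a Cayley graph can have an exponentially shorter description than a generic one. Khanna, Putterman and Sudan \cite{KPS24} began the study of such sparsifiers.

\begin{definition}[Cayley Graphs]
Let $G$ be a finite group, let $S=S^{-1}$ be a subset of $G$, and let $w:S\to\R_{\geq0}$ satisfy $w(s)=w(s^{-1})$. The graph $\Cay(G,S,w)$ has vertex set $G$, and for all $g\in G$ and $s\in S$ it has an edge $\{g,gs\}$ of weight $w(s)$.
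\end{definition}

\begin{definition}[Sparsifiers]
Let two weighted graphs on the same vertex set have Laplacians $\cL$ and $\cL'$. The second is an \emph{$\eps$-sparsifier} of the first if
\[(1-\eps)\cL\preceq\cL'\preceq(1+\eps)\cL\]
in the Loewner order. If both are Cayley graphs over $G$, we speak of an \emph{$\eps$-Cayley sparsifier}.
\end{definition}

For $G=\F_2^n$, sparsifiers with $\eps^{-2}n\cdot\poly(\log n)$ generators were constructed in \cite{KPS24,KPS25}. To our knowledge, the following are the strongest results available for abelian groups and for general groups.

\begin{theorem}[Abelian groups \cite{BKMT26}]\label{thm:abelian}
If $G$ is abelian, then every $\Cay(G,S,w)$ has an $\eps$-Cayley sparsifier with $O(\eps^{-2}\log|G|)$ generators, computable in randomized $\poly(|G|,\eps^{-1})$ time.
\end{theorem}

\begin{theorem}[General groups \cite{BKLM26}]\label{thm:general-old}
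For every finite group $G$, every unweighted Cayley graph over $G$ has an $\eps$-Cayley sparsifier with $O(\eps^{-2}\log^4|G|)$ generators, computable in randomized $\poly(|G|,\eps^{-1})$ time.
\end{theorem}

Hsieh, Lee, Mohanty, Putterman and Zhang \cite{HLMPZ26} independently proved a polylogarithmic bound similar to Theorem~\ref{thm:general-old}, and asked whether $O(\eps^{-2}\log|G|)$ generators always suffice. The proof of Theorem~\ref{thm:abelian} uses the volume method of Reis and Rothvoss \cite{RR26} together with the symmetry of the character group, so it is specific to abelian groups. The volume method has since been extended to sums of seminorms \cite{BBCPRZ26}, with a bound that is linear in the ambient dimension. Here that dimension is $|G|$. We answer the question of \cite{HLMPZ26}, and we also remove the randomness.

\begin{theorem}[Optimal Cayley Sparsification]\label{thm:cayley}
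Let $G$ be any finite group and let $\eps\in(0,1)$. Every weighted Cayley graph $\Cay(G,S,w)$ has an $\eps$-Cayley sparsifier $\Cay(G,S',w')$ with $S'\subseteq S$ and
\[|S'|\leq O(\eps^{-2}\log|G|).\]
For rational $w$ and $\eps$, it can be computed deterministically in time polynomial in $|G|$ and the input length.
\end{theorem}

Theorem~\ref{thm:cayley} is a special case of a statement about arbitrary group actions. Let a group $\Gamma$ act on a finite set $V$. An \emph{edge orbit} is an orbit of $\Gamma$ on unordered pairs of distinct vertices. A weighted graph on $V$ is \emph{$\Gamma$-invariant} if its weights are constant on each edge orbit.

\begin{theorem}[Optimal Invariant Sparsification]\label{thm:main}
Let $\Gamma$ act on $V$ with vertex orbits $V_1,\dots,V_k$, and let $\eps\in(0,1)$. Every $\Gamma$-invariant weighted graph on $V$ has a $\Gamma$-invariant $\eps$-sparsifier that is a reweighted subgraph with
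\[O\Big(\eps^{-2}\sum_{i=1}^k\log(2|V_i|)\Big)\]
edge orbits. The implied constant is absolute. Given permutations that generate the action, rational weights and rational $\eps$, the sparsifier can be computed in deterministic polynomial time.
\end{theorem}

To deduce Theorem~\ref{thm:cayley}, let $\Gamma=G$ act on $V=G$ by left multiplication. There is one vertex orbit, the edge orbits correspond to the sets $\{s,s^{-1}\}$ with $s\neq\mathrm{id}$, and the invariant graphs are exactly the weighted Cayley graphs. Loops do not affect the Laplacian and can be discarded.

\begin{remark}
We record some other special cases.
\begin{enumerate}
\item For trivial $\Gamma$, Theorem~\ref{thm:main} gives $O(|V|/\eps^2)$ edges. It thus contains the graph sparsification bound of \cite{BSS14}, up to the constant, as well as Theorem~\ref{thm:abelian}.
\item Every vertex-transitive graph on $n$ vertices has a sparsifier that keeps all of its automorphisms and has $O(\eps^{-2}\log n)$ edge orbits. The bound does not involve the order of the automorphism group, which can be exponential in $n$.
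\item Every irreducible representation of $G$ occurs in the regular one. So the weights in Theorem~\ref{thm:cayley} sparsify $\sum_s w(s)(I-\pi(s))$ for all unitary representations $\pi$ of $G$ at once, and in particular they sparsify all Schreier graphs of $(G,S,w)$.
\end{enumerate}
\end{remark}

\paragraph{Optimality of Theorems~\ref{thm:cayley} and~\ref{thm:main}.}
For constant $\eps$, every abelian group has a Cayley graph that needs $\Omega(\log|G|)$ generators \cite{BKLM26,BKMT26}. The factor $\eps^{-2}$ is also needed. For $\eps>n^{-1/2}$ there are $n$-vertex graphs all of whose $\eps$-cut sparsifiers have $\Omega(n/\eps^2)$ edges \cite{AKW14}. Replacing each edge $\{a,b\}$ by the generator $\1_a+\1_b\in\F_2^n$ gives a Cayley graph whose Laplacian eigenvalues are twice the cut values. Any $\eps$-Cayley sparsifier of it with $S'\subseteq S$ therefore has $\Omega(\eps^{-2}\log|G|)$ generators. Finally, a standard pigeonhole argument shows that the dependence on the orbit sizes in Theorem~\ref{thm:main} is always the right one.

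\begin{proposition}
For all positive integers $n_1,\dots,n_k$ with sum at least $2$, there are an action with these orbit sizes and an invariant graph whose invariant $\frac12$-sparsifiers all have at least $\frac16\sum_i\log_2(2n_i)$ edge orbits.
\end{proposition}
\begin{proof}
Let $\prod_i\Z_{n_i}$ act by translations on the disjoint union of the sets $V_i=\Z_{n_i}$. A sparsifier of the complete graph is connected, so it has at least $k-1$ edge orbits.

Now take the disjoint union of the cliques on the $V_i$. A sparsifier has no edges between different cliques. On a set $V_i$ with $n_i\geq2$ it is a circulant graph, with generators $\pm s_1,\dots,\pm s_r$ and weighted degree $d>0$, say. Suppose that $8^r<n_i$. By pigeonhole there is a nonzero $t\in\Z_{n_i}$ such that every $ts_l/n_i$ is within $1/8$ of an integer. The corresponding Laplacian eigenvalue is at most $(1-\cos\frac\pi4)d<d/3$, while the largest eigenvalue is at least $d$. This is impossible, as all nontrivial eigenvalues lie in $[n_i/2,3n_i/2]$. So this graph needs $\frac13\sum_i\log_2n_i$ edge orbits. The larger of the two lower bounds is at least $\frac16\sum_i\log_2(2n_i)$.
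\end{proof}

For the complete graph, Theorem~\ref{thm:cayley} gives a weighted form of the Alon--Roichman theorem \cite{AR94}, which was derandomized by Wigderson and Xiao \cite{WX08}. It shows that the same number of generators suffices for every Cayley graph. Another consequence concerns Hamiltonians $\sum_iw_i(I-Q_i)$, where $w_i\geq0$ and the $Q_i$ are signed Pauli strings on $n$ qubits. The $Q_i$ lie in a group of order $4^{n+1}$, so $O(n/\eps^2)$ reweighted terms preserve the energy of every state within a factor $1\pm\eps$, with no assumption on locality. For $r$-local strings, $\widetilde O_r(n/\eps^2)$ terms were obtained in \cite{BBP26} by a faster algorithm. Like the algorithm of \cite{BKMT26}, ours is polynomial in $|G|$ and not in $\log|G|$, so it does not yield explicit $\eps$-biased codes.

\section{Preliminaries}

All matrices are real. We write $\odot$ for the entrywise product of vectors or of matrices. We write $\1_T$ for the indicator vector of a set $T$, $\1_s$ for a coordinate vector, and $\1$ for the all-ones vector.

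\paragraph{Orbit Laplacians.}
Fix an action of $\Gamma$ on $V$. We may assume that $\Gamma$ is a group of permutations of $V$. Put $n=|V|$, $n_i=|V_i|$ and
\[\Lambda:=\sum_{i=1}^k\big(1+\ln(1+n_i)\big)=\Theta\Big(\sum_{i=1}^k\log(2n_i)\Big).\]
Let $P_i$ be the diagonal projection onto the coordinates in $V_i$, and let $D=\sum_in_iP_i$. A matrix is \emph{invariant} if it commutes with the permutation matrices of $\Gamma$. Let $\cE$ be the set of edge orbits. For $s\in\cE$ and $x\in\R^\cE$, define the invariant matrices
\[
\cL_s:=\sum_{\{a,b\}\in s}(\1_a-\1_b)(\1_a-\1_b)^\top,\qquad
L_s:=\frac{D^{1/2}\cL_sD^{1/2}}{2|s|},\qquad
L(x):=\sum_{s\in\cE}x_sL_s.
\]
We identify $w\in\R_{\geq0}^\cE$ with the invariant graph in which each edge of $s$ has weight $w_s/(2|s|)$. Its Laplacian is $D^{-1/2}L(w)D^{-1/2}$. Hence $w'$ is an $\eps$-sparsifier of $w$ exactly when
\[(1-\eps)L(w)\preceq L(w')\preceq(1+\eps)L(w).\]
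We denote this relation by $w'\approx_\eps w$, and we allow $\eps\geq1$.

Suppose that $s$ joins $V_i$ to $V_j$. In the graph $s$, each vertex of $V_i$ has degree $|s|/n_i$ if $i\neq j$, and degree $2|s|/n_i$ if $i=j$. In both cases
\begin{equation}\label{eq:Ls}
L_s=\tfrac12(P_i+P_j)-A_s,
\end{equation}
where $A_s$ is entrywise nonnegative and is supported on the pairs in $s$. Replacing $\1_a-\1_b$ by $\1_a+\1_b$ in the definition shows that $\frac12(P_i+P_j)+A_s\succeq0$. Therefore $0\preceq L_s\preceq2I$.

\paragraph{Positive Definite Kernels.}
For $\phi\in\R^\cE$, let $M_\phi$ be the symmetric matrix with unit diagonal whose $(a,b)$ entry is $\phi(s)$ whenever $\{a,b\}\in s$. Define
\[\cP:=\{\phi\in\R^\cE:M_\phi\succeq0\}\subseteq[-1,1]^\cE.\]
For Cayley graphs, $\cP$ is the set of real normalized positive definite functions on $G$. We need two classical facts, and we include their short proofs.

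\begin{fact}[Schoenberg \cite{Sch38}]\label{fact:schoenberg}
Let $Y\succeq0$ and put $\psi(s)=\tr(YL_s)$. Then $e^{-\beta\psi}\in\cP$ for all $\beta\geq0$.
\end{fact}
\begin{proof}
Averaging $Y$ over $\Gamma$ does not change $\psi$, so assume that $Y$ is invariant. Let $D^{1/2}YD^{1/2}$ be the Gram matrix of vectors $(v_a)_{a\in V}$. Then $\psi(s)=\frac12\|v_a-v_b\|^2$ for every $\{a,b\}\in s$. The matrix with entries
\[e^{-\beta\|v_a-v_b\|^2/2}=e^{-\beta\|v_a\|^2/2}\,e^{-\beta\|v_b\|^2/2}\sum_{r\geq0}\frac{\beta^r}{r!}\ip{v_a^{\otimes r}}{v_b^{\otimes r}}\]
is positive semidefinite and has unit diagonal.
\end{proof}

\begin{fact}[Bapat and Sunder \cite{BS85}]\label{fact:schur}
Let $M\succeq0$ have unit diagonal, let $H\succ0$, and let $f:(0,\infty)\to\R$ be convex. Then $M\odot H\succ0$ and $\tr f(M\odot H)\leq\tr f(H)$.
\end{fact}
\begin{proof}
Write $M=\sum_lu_lu_l^\top$ and $U_l=\operatorname{diag}(u_l)$. Then $\sum_lU_l^2=I$ and $M\odot H=\sum_lU_lHU_l$. Take orthonormal eigenbases $(y_a)$ of $H$ and $(y'_b)$ of $M\odot H$, with eigenvalues $\alpha_a$ and $\alpha'_b$. We have $\alpha'_b=\sum_aC_{ba}\alpha_a$, where $C_{ba}=\sum_l\ip{y'_b}{U_ly_a}^2$ is doubly stochastic. Now apply Jensen's inequality.
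\end{proof}

\paragraph{Trace Functions.}
We use the following standard formulas; see \cite[Section~V.3]{Bha97}.

\begin{fact}\label{fact:derivative}
Let $f$ be smooth on $(0,\infty)$, let $H\succ0$ have eigenvalues $\alpha_a$, and let $X$ be symmetric with entries $X_{ab}$ in an orthonormal eigenbasis of $H$. At $t=0$,
\[
\frac{d}{dt}\tr f(H+tX)=\tr(f'(H)X),\qquad
\frac{d^2}{dt^2}\tr f(H+tX)=\sum_{a,b}\frac{f'(\alpha_a)-f'(\alpha_b)}{\alpha_a-\alpha_b}X_{ab}^2,
\]
where the quotient means $f''(\alpha_a)$ if $\alpha_a=\alpha_b$.
\end{fact}

\section{Proof Overview}

As in \cite{RR20,RR26,BKMT26}, we shrink the support of $w$ by a constant factor at a time. A step that starts with $m$ orbits has error $O(\sqrt{\Lambda/m})$, so the errors form a geometric series. The difference lies in how a step is carried out. We first aim only to make most of the weights small.

\begin{theorem}[Soft Sparsification]\label{thm:soft}
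Let $w\in\R_{\geq0}^\cE$ have support $S$ of size $m\geq1$, and let $\eps>0$. There is $z\in\R_{\geq0}^S$ such that $w\odot z\approx_\eps w$ and
\[\sum_{s\in S}\min\{1,z_s\}\leq\frac{40\sqrt{m\Lambda}}{\eps}.\]
\end{theorem}

Small weights can then be made exactly zero. Weights that have shrunk by a factor of $4$ can tolerate twice the relative error, so we apply Theorem~\ref{thm:soft} to them again, and after $O(\log(1/\eps))$ rounds we delete what is left.

\paragraph{From additive to multiplicative error.}
Consider a Cayley graph with $w=\1_S$. Put each $s\in S$ into a set $T$ with a small constant probability $p$, and let $h=\1_S-\1_T/p$. Matrix concentration \cite{AW02} gives
\[\sup_{\phi\in\cP}|\ip h\phi|=O\big(\sqrt{m\log|G|}\big)\]
when $m\geq\log|G|$. This is an additive guarantee, and it does not control small eigenvalues. We therefore look for the sparsifier that places the least total weight outside $T$. This is a semidefinite program. Its dual variables are two functions $\psi^\pm$ of the form in Fact~\ref{fact:schoenberg}, and its dual objective is
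\[\sum_s(\psi^+-\psi^-)(s)-\eps\sum_s(\psi^++\psi^-)(s).\]
The functions $\psi^\pm$ are unbounded, but $e^{-\eps\psi^\pm}$ lie in $\cP$, and
\[\eps^{-1}\big(e^{-\eps\psi^-}-e^{-\eps\psi^+}\big)=\tau\odot(\psi^+-\psi^-)\qquad\text{with}\qquad0\leq1-\tau\leq\eps(\psi^++\psi^-).\]
The loss $1-\tau$ is paid for by the second term of the dual objective. Together with the dual constraints, this bounds the optimum by $2\eps^{-1}\sup_{\phi\in\cP}|\ip h\phi|=O(\eps^{-1}\sqrt{m\log|G|})$.

\paragraph{Arbitrary weights.}
For general $w$ we split $S$ into dyadic weight classes. We cannot afford to pay $\Lambda$ for each class, so we charge each class to the decrease of a convex potential $F$ whose total decrease is at most $\Lambda$. The potential is also a pessimistic estimator in the sense of \cite{WX08}, which makes the choice of $T$ deterministic. Its key property is a monotonicity under entrywise multiplication by elements of $\cP$. This takes the place of the invariance under multiplication by characters used in \cite{BKMT26}.

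For one vertex orbit, the usual potential $\ln\tr e^{-L(x)}$ would serve. To handle $k$ orbits without losing a factor of $\log k$, we use the free energy of an ideal Bose gas, with one Lagrange multiplier for each orbit. The idea of removing logarithms in sparsification by changing the matrix potential appears in \cite{BSS14,ALO15}.

\section{Proof of Theorem~\ref{thm:main}}

We begin with the potential. Let $f(t)=-\ln(1-e^{-t})$, which is positive and convex on $(0,\infty)$. For $H\succ0$ put
\[\cB(H):=\tr f(H),\qquad\sigma(H):=-f'(H)=(e^H-I)^{-1}=\sum_{r\geq1}e^{-rH}.\]

\begin{proposition}\label{prop:hessian}
Let $H\succ0$, let $\sigma=\sigma(H)$, and let $X\neq0$ be symmetric. At $t=0$,
\[\frac d{dt}\cB(H+tX)=-\tr(\sigma X),\qquad0<\frac{d^2}{dt^2}\cB(H+tX)\leq\tr(\sigma X^2)+\tr(\sigma X\sigma X).\]
\end{proposition}
\begin{proof}
We apply Fact~\ref{fact:derivative}. Let $\nu_a=1/(e^{\alpha_a}-1)$ be the eigenvalues of $\sigma$. For given $a,b$ put $u=\nu_a(1+\nu_b)$ and $v=\nu_b(1+\nu_a)$. Then $u-v=\nu_a-\nu_b$ and $\ln u-\ln v=\alpha_b-\alpha_a$. So the coefficient of $X_{ab}^2$ is the logarithmic mean $(u-v)/(\ln u-\ln v)$, which is read as $u$ when $u=v$. It is positive and at most the arithmetic mean $\frac12(\nu_a+\nu_b)+\nu_a\nu_b$. Summing over $a,b$ gives the claim.
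\end{proof}

For $x\in\R^\cE$, whose entries may have either sign, define
\[
F(x):=\min_{\lambda\in\R^k}\Big\{\cB\Big(L(x)+\sum_i\lambda_iP_i\Big)+\sum_i\lambda_i\Big\},\qquad Z(x):=F(x)+\ip\1x.
\]
The minimum is over those $\lambda$ for which the argument of $\cB$ is positive definite.

\begin{lemma}\label{lem:potential}
The function $F$ is smooth and convex on $\R^\cE$. Write $\phi_x:=\nabla Z(x)=\1+\nabla F(x)$. Then:
\begin{enumerate}
\item[(a)] $F\geq0$ everywhere, and $F(0)\leq\Lambda$.
\item[(b)] $\phi_x\in\cP$ for all $x$, and $\phi_x\geq0$ if $x\geq0$.
\item[(c)] $\partial_s^2F(x)\leq4(1-\phi_x(s))$ for all $x$ and all $s\in\cE$.
\item[(d)] $Z(\phi\odot x)\leq Z(x)$ for all $x$ and all $\phi\in\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $x$, the admissible $\lambda$ form a nonempty open convex set on which $\lambda_i>-\|L(x)\|$ for all $i$. The objective tends to infinity at the boundary of this set and as $\|\lambda\|\to\infty$. By Proposition~\ref{prop:hessian}, its Hessian in $\lambda$ is positive definite. So there is a unique minimizer $\lambda(x)$, and it is smooth in $x$ by the implicit function theorem. The objective is jointly convex in $(x,\lambda)$, so $F$ is convex.

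Put $H=L(x)+\sum_i\lambda_i(x)P_i$ and $\sigma=\sigma(H)$. Both matrices are invariant and positive definite. Stationarity in $\lambda$ gives
\begin{equation}\label{eq:stationary}
\tr(\sigma P_i)=1\qquad\text{for all }i.
\end{equation}
For $t$ near $0$ we have $F(x+t\1_s)\leq\cB(H+tL_s)+\sum_i\lambda_i(x)$, with equality at $t=0$. Comparing derivatives at $t=0$, we get
\begin{equation}\label{eq:derivs}
\partial_sF(x)=-\tr(\sigma L_s),\qquad\partial_s^2F(x)\leq\tr(\sigma L_s^2)+\tr(\sigma L_s\sigma L_s).
\end{equation}

(a) The vector $u=D^{-1/2}\1\in\R^V$ satisfies $L_su=0$ and $u^\top P_iu=1$. Hence $\sum_i\lambda_i(x)=u^\top Hu>0$, and $F(x)>0$. For $x=0$, the choice $\lambda_i=\ln(1+n_i)$ gives
\[F(0)\leq\sum_i\big(n_i\ln(1+1/n_i)+\ln(1+n_i)\big)\leq\Lambda.\]

(b) By invariance and \eqref{eq:stationary}, the diagonal of $\sigma$ equals $1/n_i$ on $V_i$. So $D^{1/2}\sigma D^{1/2}=M_\phi$ for some $\phi\in\cP$. Then $\tr(\sigma L_s)=\tr(M_\phi\cL_s)/(2|s|)=1-\phi(s)$, and \eqref{eq:derivs} shows that $\phi_x=\phi$. If $x\geq0$, the off-diagonal entries of $-H$ are nonnegative. Then each $e^{-rH}$ is entrywise nonnegative, and so is $\sigma$.

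(c) Put $q=\tr(\sigma L_s)=1-\phi_x(s)\in[0,2]$. Since $L_s^2\preceq2L_s$, we have $\tr(\sigma L_s^2)\leq2q$. Since $\sigma^{1/2}L_s\sigma^{1/2}$ is positive semidefinite with trace $q$, we have $\tr(\sigma L_s\sigma L_s)\leq q^2\leq2q$. Now use \eqref{eq:derivs}.

(d) By \eqref{eq:Ls}, $L(x)=\sum_ic_iP_i-\sum_sx_sA_s$ for numbers $c_i$ with $\sum_ic_i=\ip\1x$. Substituting $\mu_i=\lambda_i+c_i$ gives
\[Z(x)=\min_{\mu\in\R^k}\Big\{\cB\Big(\sum_i\mu_iP_i-\sum_sx_sA_s\Big)+\sum_i\mu_i\Big\}.\]
We have $M_\phi\odot P_i=P_i$ and $M_\phi\odot A_s=\phi(s)A_s$. By Fact~\ref{fact:schur}, a vector $\mu$ that is admissible for $x$ is admissible for $\phi\odot x$, with no larger objective value.
\end{proof}

We draw two consequences. The first is the additive bound that we will apply to dual solutions. Write
\[J(b,x):=F(b+x)+F(b-x)-2F(b)=Z(b+x)+Z(b-x)-2Z(b).\]

\begin{lemma}\label{lem:additive}
For all $b\in\R_{\geq0}^\cE$, $x\in\R^\cE$ and $\phi^+,\phi^-\in\cP$,
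\[\ip x{\phi_b\odot(\phi^--\phi^+)}\leq J(b,x)+\ip b{(\1-\phi^+)+(\1-\phi^-)}.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:potential}(d) and the convexity of $Z$,
\begin{align*}
Z(b+x)\geq Z(\phi^-\odot(b+x))&\geq Z(b)+\ip{\phi_b}{\phi^-\odot(b+x)-b}\\
&\geq Z(b)+\ip x{\phi_b\odot\phi^-}-\ip b{\1-\phi^-}.
\end{align*}
The last step uses $b\geq0$, $\phi_b\leq\1$ and $\phi^-\leq\1$. In the same way,
\[Z(b-x)\geq Z(b)-\ip x{\phi_b\odot\phi^+}-\ip b{\1-\phi^+}.\]
Add the two inequalities.
\end{proof}

The second says that a small positive drift compensates for noise in one coordinate.

\begin{lemma}\label{lem:step}
Let $X$ be a random variable with $\E X=0$, $|X|\leq1/4$ and $\E X^2\leq\kappa/4$. Then for all $y\in\R^\cE$ and $s\in\cE$,
\[\E\,F\big(y+(\kappa+X)\1_s\big)\leq F(y).\]
\end{lemma}
\begin{proof}
Let $g(t)=F(y+t\1_s)$ and $q(t)=-g'(t)$. By Lemma~\ref{lem:potential}(b) and (c), $q\geq0$ and $q'\geq-4q$, so $e^{4t}q(t)$ is nondecreasing. Thus $q(t)\geq q(0)e^{-4t}$ for $t\geq0$, and $q(t)\leq q(0)e^{-4t}$ for $t\leq0$. Integrating gives, for $t$ of either sign,
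\[g(t)\leq g(0)+\tfrac14q(0)(e^{-4t}-1).\]
Since $e^u\leq1+u+u^2$ for $|u|\leq1$, we have $\E e^{-4(\kappa+X)}\leq e^{-4\kappa}(1+4\kappa)\leq1$.
\end{proof}

We can now prove the soft sparsification theorem.

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
Put $R=\sqrt{m\Lambda}/\eps$. If $\eps\geq1$, take $z=0$. Otherwise, if $m\leq40R$, take $z=\1$. In the remaining case, fix $p$ with $19R\leq pm\leq20R$, so that $p\leq1/2$, and put
\[\kappa:=p\eps^2/256.\]
For $j\in\Z$ define
\[S_j:=\{s\in S:2^{-j}<\eps w_s\leq2^{1-j}\},\qquad b_j:=\kappa\sum_{i\leq j}\1_{S_i},\qquad\Delta_j:=F(b_{j-1})-F(b_j).\]
All sums over $j$ below run over the nonempty classes $S_j$. The $\Delta_j$ telescope, so Lemma~\ref{lem:potential}(a) gives
\begin{equation}\label{eq:telescope}
\sum_j\Delta_j=F(0)-F(\kappa\1_S)\leq\Lambda.
\end{equation}
By convexity, $\Delta_j\geq\ip{\nabla F(b_j)}{b_{j-1}-b_j}=\kappa\sum_{s\in S_j}(1-\phi_{b_j}(s))$. Hence
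\begin{equation}\label{eq:near-one}
\sum_j\sum_{s\in S_j}\big(1-\phi_{b_j}(s)\big)\leq\frac\Lambda\kappa.
\end{equation}

\medskip\noindent\emph{Step 1: choosing the sample.}
For $\xi\in\{0,1\}^S$, put $T=\supp\xi$ and $h_s=1-\xi_s/p$. Define $x_j\in\R^\cE$ by
\[x_j(s):=4\kappa\,2^jw_sh_s\quad\text{for }s\in S_j,\qquad x_j(s):=0\quad\text{otherwise}.\]
For $s\in S_j$ we have $4\kappa2^jw_s\leq8\kappa/\eps=p\eps/32$. If $\xi_s$ is Bernoulli with mean $p$, then $\E h_s=0$, $|h_s|\leq1/p$ and $\E h_s^2\leq1/p$. So $|x_j(s)|\leq1/32$ and $\E x_j(s)^2\leq p\eps^2/1024=\kappa/4$. Both $x_j(s)$ and $-x_j(s)$ therefore satisfy the hypotheses of Lemma~\ref{lem:step}.

Fix $j$ and start from $y^+=y^-=b_{j-1}$. Go through the elements $s\in S_j$ one at a time. For each, choose $\xi_s$ and add $(\kappa\pm x_j(s))\1_s$ to $y^\pm$. By Lemma~\ref{lem:step}, a Bernoulli choice of $\xi_s$ does not increase the expectation of
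\begin{equation}\label{eq:estimator}
F(y^+)+F(y^-)+4\kappa\sum_{s\in S_j\text{ already processed}}(\xi_s-p).
\end{equation}
So we may choose the value of $\xi_s$ that makes \eqref{eq:estimator} smaller, and then \eqref{eq:estimator} never increases. At the end $y^\pm=b_j\pm x_j$, and
\[J(b_j,x_j)+4\kappa\big(|T\cap S_j|-p|S_j|\big)\leq2\Delta_j.\]
Summing over $j$ and using \eqref{eq:telescope}, we obtain
\begin{equation}\label{eq:sample}
|T|+\frac1{4\kappa}\sum_jJ(b_j,x_j)\leq pm+\frac\Lambda{2\kappa}.
\end{equation}

\medskip\noindent\emph{Step 2: the repair program.}
With $T$ fixed, consider
\begin{equation}\label{eq:sdp}
\mathrm{OPT}:=\min\Big\{\sum_{s\in S\setminus T}z_s\;:\;z\in\R_{\geq0}^S,\ \ (1-\eps)L(w)\preceq L(w\odot z)\preceq(1+\eps)L(w)\Big\}.
\end{equation}
Taking traces in the upper constraint shows that the feasible set is compact. Every $L_s$ with $s\in S$ vanishes on $\ker L(w)$, so we may restrict the matrix constraints to the range of $L(w)$. There $z=\1$ is strictly feasible. By Slater's theorem, strong duality holds.

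Let $Y^+\succeq0$ and $Y^-\succeq0$ be multipliers for the lower and the upper constraint, extended by zero on $\ker L(w)$. Put
\[
\psi^\pm(s):=\tr(Y^\pm L_s),\qquad\psi:=\psi^++\psi^-,\qquad d_s:=w_s\big(\psi^+(s)-\psi^-(s)\big),\qquad U:=\sum_{s\in S}w_s\psi(s).
\]
The Lagrangian is $\sum_sz_s(1-\xi_s-d_s)+\sum_sd_s-\eps U$. Therefore
\begin{equation}\label{eq:dual}
\mathrm{OPT}=\sup\Big\{\sum_{s\in S}d_s-\eps U\;:\;Y^\pm\succeq0,\ \ d_s\leq1-\xi_s\text{ for all }s\in S\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3: bounding the dual.}
Fix a feasible pair $Y^\pm$ in \eqref{eq:dual}, and note that $\psi^\pm\geq0$. By Fact~\ref{fact:schoenberg},
\[\phi_j^\pm:=\exp(-2^{-j}\psi^\pm)\in\cP.\]
For $s\in S_j$ define
\[
\tau_s:=\int_0^1\exp\Big(-2^{-j}\big(t\psi^+(s)+(1-t)\psi^-(s)\big)\Big)\,dt,\qquad\theta_s:=\phi_{b_j}(s)\,\tau_s.
\]
The fundamental theorem of calculus and the bound $1-e^{-u}\leq u$ give
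\begin{equation}\label{eq:tau}
\tau_sd_s=2^jw_s\big(\phi_j^-(s)-\phi_j^+(s)\big),\qquad1-\tau_s\leq2^{-j-1}\psi(s)\leq\tfrac\eps2w_s\psi(s).
\end{equation}
Both $\tau_s$ and $\phi_{b_j}(s)$ lie in $[0,1]$, the latter by Lemma~\ref{lem:potential}(b). So $\theta_s\in[0,1]$ and $1-\theta_s\leq(1-\phi_{b_j}(s))+(1-\tau_s)$. By \eqref{eq:near-one} and \eqref{eq:tau},
\begin{equation}\label{eq:theta}
\sum_{s\in S}(1-\theta_s)\leq\frac\Lambda\kappa+\frac\eps2U.
\end{equation}

Next we claim that
\begin{equation}\label{eq:pointwise}
d_s\leq\theta_sh_sd_s+(1-\theta_s)\qquad\text{for every }s\in S.
\end{equation}
If $s\notin T$, then $h_s=1$ and $d_s\leq1$, so $(1-\theta_s)d_s\leq1-\theta_s$. If $s\in T$, then $h_s\leq0$ and $d_s\leq0$, so the right side is nonnegative and the left side is nonpositive. This proves the claim.

By \eqref{eq:tau}, the definition of $x_j$ and Lemma~\ref{lem:additive},
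\[
4\kappa\sum_{s\in S_j}\theta_sh_sd_s=\ip{x_j}{\phi_{b_j}\odot(\phi_j^--\phi_j^+)}\leq J(b_j,x_j)+2^{-j}\ip{b_j}\psi,
\]
where we also used $\1-\phi_j^\pm\leq2^{-j}\psi^\pm$. An element $s\in S_i$ lies in the support of $b_j$ only when $j\geq i$, and $\sum_{j\geq i}2^{-j}\leq2^{1-i}\leq2\eps w_s$. Hence $\sum_j2^{-j}\ip{b_j}\psi\leq2\kappa\eps U$, and
\begin{equation}\label{eq:noise}
\sum_{s\in S}\theta_sh_sd_s\leq\frac1{4\kappa}\sum_jJ(b_j,x_j)+\frac\eps2U.
\end{equation}
Now sum \eqref{eq:pointwise} over $s$, and insert \eqref{eq:theta} and \eqref{eq:noise}. The two terms $\frac\eps2U$ cancel against the term $-\eps U$ in \eqref{eq:dual}, which leaves
\[\mathrm{OPT}\leq\frac1{4\kappa}\sum_jJ(b_j,x_j)+\frac\Lambda\kappa.\]
Let $z$ be optimal in \eqref{eq:sdp}. By \eqref{eq:sample} and the choice of $p$,
\begin{equation}\label{eq:final}
\sum_{s\in S}\min\{1,z_s\}\leq|T|+\mathrm{OPT}\leq pm+\frac{3\Lambda}{2\kappa}=pm+\frac{384R^2}{pm}\leq39.5R.
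\end{equation}
This proves the theorem.
\end{proof}

The next lemma turns small weights into zeros.

\begin{lemma}\label{lem:hard}
Let $w\in\R_{\geq0}^\cE$ have support of size $m$, and let $\delta\in(0,1)$. There is $u\in\R_{\geq0}^\cE$ with $\supp u\subseteq\supp w$, $u\approx_{2\delta}w$ and $|\supp u|\leq320\sqrt{m\Lambda}/\delta$.
\end{lemma}
\begin{proof}
Let $v_0=w$. Given $v_r\neq0$, apply Theorem~\ref{thm:soft} to $v_r$ with accuracy $2^r\delta$, and call the result $z_r$. Split
\[v_r\odot z_r=u_r+v_{r+1},\]
where $u_r$ consists of the coordinates with $z_r(s)>1/4$ and $v_{r+1}$ consists of the others. Once $2^r\delta\geq1$ we take $z_r=0$. So the process reaches the zero vector after at most $\lceil\log_2(1/\delta)\rceil+1$ rounds.

By induction, $0\leq v_r\leq4^{-r}w$. By Theorem~\ref{thm:soft}, $|\supp u_r|\leq160\sqrt{m\Lambda}/(2^r\delta)$. So $u:=\sum_ru_r$ has support of the required size. Moreover $u-w=\sum_r(v_r\odot z_r-v_r)$, and
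\[\pm L(v_r\odot z_r-v_r)\preceq2^r\delta\,L(v_r)\preceq2^{-r}\delta\,L(w).\]
Summing over $r$ gives $u\approx_{2\delta}w$.
\end{proof}

It remains to iterate, and to check the running time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w^{(0)}=w$ and write $m_t=|\supp w^{(t)}|$. While $m_t>10^8\Lambda/\eps^2$, choose $\delta_t$ with
\[640\sqrt{\Lambda/m_t}\leq\delta_t\leq700\sqrt{\Lambda/m_t},\]
and let $w^{(t+1)}$ be the result of applying Lemma~\ref{lem:hard} to $w^{(t)}$ with $\delta=\delta_t$. Then $m_{t+1}\leq m_t/2$ and $w^{(t+1)}\approx_{2\delta_t}w^{(t)}$. Summing the geometric series backwards from the last step gives
\[\sum_t2\delta_t\leq\frac{1400\cdot10^{-4}\,\eps}{1-2^{-1/2}}\leq\frac\eps2.\]
Hence $\prod_t(1-2\delta_t)\geq1-\eps$ and $\prod_t(1+2\delta_t)\leq e^{\eps/2}\leq1+\eps$. The final vector is an $\eps$-sparsifier of $w$, and it is supported on at most $10^8\Lambda/\eps^2$ of the original edge orbits.

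\medskip\noindent\emph{Running time.}
The vertex orbits and edge orbits are found by graph search. Since $m\leq n^2$, the construction calls Theorem~\ref{thm:soft} $O(\log^2n)$ times, each time with accuracy at least $1/n$. We choose each $\delta_t$ and $p$ to be a rational number with $O(\log n)$ bits, and then $\kappa\geq1/\poly(n)$. In a nontrivial call $R\geq1$, so \eqref{eq:final} leaves an additive slack of at least $1/2$. This slack absorbs the numerical errors in the following two computations, both of which use the ellipsoid method \cite{GLS88}.

First, Step 1 evaluates $F$ at $O(m)$ points $y$ with $\|y\|_\infty\leq1$. An error of $\zeta$ in each evaluation adds $O(m\zeta/\kappa)$ to \eqref{eq:sample}, so inverse polynomial accuracy is enough. At the minimizer that defines $F(y)$, equation \eqref{eq:stationary} gives $\tr\sigma=k$, and hence $H\succeq\ln(1+1/k)I$. We also have $\lambda_i\geq-2m$ and $\sum_i\lambda_i\leq F(y)\leq\poly(n)$. We may therefore minimize over the convex set on which $H\succeq I/(4n)$ and $\|\lambda\|_\infty\leq\poly(n)$. This set contains a unit ball, and the objective is convex and $\poly(n)$-Lipschitz on it.

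Second, we solve \eqref{eq:sdp} to within $1/10$. After conjugation by $D^{-1/2}$ its constraints are rational, so they have an exact polynomial-time separation oracle. Writing $\eps$ for the accuracy of the call, the feasible set contains the box $[1-\eps,1+\eps]^S$, and it satisfies $z_s\leq2\tr L(w)/\tr(w_sL_s)$. So we can find a feasible point $z$ of the required quality in polynomial time. To control bit lengths, let $\gamma=1/(100m)$. The box of radius $\gamma\eps$ around $(1-\gamma)z+\gamma\1$ is feasible by convexity. It contains a point whose coordinates have a common denominator of size $\poly(n)$, and moving to that point raises the cost by at most $2\gamma m$. Each call thus adds $O(\log n)$ bits to the denominators of the weights. The weights stay bounded by a polynomial in $n$ times the total initial weight, so all numbers have polynomial length.
\end{proof}

\begin{thebibliography}{BBC+26}

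\bibitem[AKW14]{AKW14} A.~Andoni, R.~Krauthgamer and D.~P.~Woodruff. The sketching complexity of graph cuts. arXiv:1403.7058, 2014.

\bibitem[ALO15]{ALO15} Z.~Allen-Zhu, Z.~Liao and L.~Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. In \emph{STOC}, 2015.

\bibitem[AR94]{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures \& Algorithms}, 5(2):271--284, 1994.

\bibitem[AW02]{AW02} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. \emph{IEEE Transactions on Information Theory}, 48(3):569--579, 2002.

\bibitem[BBC+26]{BBCPRZ26} A.~Basu, J.~Brakensiek, Y.~Chen, A.~Putterman, V.~Reis and Z.~Zhang. Optimal sparsifiers for Minkowski sums and sums of seminorms. ECCC TR26-132, 2026.

\bibitem[BBP26]{BBP26} A.~Basu, J.~Brakensiek and A.~Putterman. Many Hamiltonians are sparsifiable. arXiv:2605.02211, 2026.

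\bibitem[Bha97]{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem[BK96]{BK96} A.~A.~Bencz\'ur and D.~R.~Karger. Approximating $s$-$t$ minimum cuts in $\widetilde O(n^2)$ time. In \emph{STOC}, 1996.

\bibitem[BKLM26]{BKLM26} A.~Basu, P.~K.~Kothari, Y.~P.~Liu and R.~Meka. Sparsifying sums of positive semidefinite matrices. In \emph{SODA}, 2026. arXiv:2508.08169.

\bibitem[BKMT26]{BKMT26} A.~Basu, P.~K.~Kothari, R.~Meka and S.~Tudose. Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

\bibitem[BS85]{BS85} R.~B.~Bapat and V.~S.~Sunder. On majorization and Schur products. \emph{Linear Algebra and its Applications}, 72:107--117, 1985.

\bibitem[BSS14]{BSS14} J.~Batson, D.~A.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM Review}, 56(2):315--334, 2014.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

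\bibitem[HLM+26]{HLMPZ26} J.-T.~Hsieh, D.~Z.~Lee, S.~Mohanty, A.~Putterman and R.~Y.~Zhang. Sparsifying Cayley graphs on every group. In \emph{SODA}, 2026. arXiv:2508.08078.

\bibitem[KPS24]{KPS24} S.~Khanna, A.~Putterman and M.~Sudan. Code sparsification and its applications. In \emph{SODA}, 2024.

\bibitem[KPS25]{KPS25} S.~Khanna, A.~Putterman and M.~Sudan. Efficient algorithms and new characterizations for CSP sparsification. In \emph{STOC}, 2025.

\bibitem[RR20]{RR20} V.~Reis and T.~Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. In \emph{SODA}, 2020.

\bibitem[RR26]{RR26} V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.

\bibitem[Sch38]{Sch38} I.~J.~Schoenberg. Metric spaces and positive definite functions. \emph{Transactions of the AMS}, 44(3):522--536, 1938.

\bibitem[SS11]{SS11} D.~A.~Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM Journal on Computing}, 40(6):1913--1926, 2011.

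\bibitem[ST11]{ST11} D.~A.~Spielman and S.-H.~Teng. Spectral sparsification of graphs. \emph{SIAM Journal on Computing}, 40(4):981--1025, 2011.

\bibitem[WX08]{WX08} A.~Wigderson and D.~Xiao. Derandomizing the Ahlswede--Winter matrix-valued Chernoff bound using pessimistic estimators, and applications. \emph{Theory of Computing}, 4:53--76, 2008.

\end{thebibliography}
\end{document}
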